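\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\tc}{\widetilde{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Cardy's formula for VOAs]
{Zhu's $C_2$-algebra, Cardy's formula and effective central charges of
vertex operator algebras}
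\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Cardy's formula, up to a polynomial factor, for every irreducible
module of every self-dual, finitely strongly generated vertex operator algebra
of CFT type. Neither rationality nor modular invariance is assumed.
For the algebra itself, Cardy's expression is an upper bound in every weight.
The resulting effective central charge can be computed at an arbitrary point of
the spectrum of Zhu's $C_2$-algebra, and it lies between the rank of the Poisson
structure and the dimension of the tangent space at that point.
We also show that the effective central charges of the self-dual algebras
strongly generated in bounded weights form a closed well-ordered set.
\end{abstract}

\maketitle

\section{Introduction}

Let $V = \bigoplus_{n \ge 0} V_{(n)}$ be a vertex operator algebra with
$V_{(0)} = \C\1$ and $R_V = V/C_2(V)$ its $C_2$-algebra \cite{Zhu}.
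We say that $V$ is of type $(d_1,\ldots,d_r)$ if it is strongly generated by
$r$ vectors of positive weights $d_1,\ldots,d_r$, or equivalently, if $R_V$ is
generated by elements of these weights. For a $V$-module
$M = \bigoplus_{n \ge 0} M(n)$ with $M(0) \ne 0$, set
\begin{equation*}
Z_M(t) = \sum_{n \ge 0} \dim M(n)\, e^{-tn}, \qquad t > 0.
\end{equation*}
Cardy's formula \cite{Cardy} describes the growth of $Z_M(t)$ as $t \to 0$ in a
rational conformal field theory. Kac and Wakimoto \cite{KW} proposed that a
formula
\begin{equation}\label{eq:KW}
Z_M(t) \sim A\, t^{B} e^{\pi^2 \tc/6t} \qquad (t \to 0)
\end{equation}
should hold for much more general representations of positive energy.
The number $\tc$ is called the effective central charge.

For vertex operator algebras, the general results on \eqref{eq:KW} rest on
modular invariance, and thus on a finiteness condition for $R_V$. Modular
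invariance holds if $R_V$ is finite dimensional \cite{Miyamoto, Zhu}, and it
has been extended to the quasi-lisse case, where $\Spec R_V$ has finitely many
symplectic leaves \cite{AEL, AK}; see \cite{AEM} for the resulting asymptotics.
Arakawa, Lam and Yamada \cite{ALY} proved that $R_V$ is finite dimensional for
the parafermion vertex operator algebras of positive integral level. Their work
also illustrates how special this property is. The parafermion algebra for
$\widehat{sl}_2$ is the simple quotient of an algebra of type $(2,3,4,5)$ whose
$C_2$-algebra has Krull dimension two, and finiteness is due to a singular
vector at the given level. Likewise, a simple affine vertex operator algebra is
quasi-lisse only at special levels \cite{ADS}. If $R_V$ is merely finitely
generated, we know of no earlier proof that $t \log Z_V(t)$ has a limit.

In this paper we treat the case of an arbitrary finitely generated $R_V$.
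We call $V$ self-dual if it is isomorphic to its contragredient module, which
means that $V$ is simple and $L(1)V_{(1)} = 0$ \cite{Li1}. Let $V$ be of type
$(d_1,\ldots,d_r)$ and put $\kappa = \sum_i (d_i - \frac12)$. Our first results
are the following (Theorems \ref{thm:lower}, \ref{thm:upper} and
\ref{thm:modules}), where $0 < t \le 1$ in (1) and (3), and $C > 0$ depends
only on the type.
\begin{enumerate}
\item The limit $\tc(V) = \lim_{t \to 0} (6t/\pi^2) \log Z_V(t)$ exists, and
\begin{equation*}
Z_V(t) \ge C^{-1} t^{\kappa} e^{\pi^2 \tc(V)/6t}.
\end{equation*}
\item If $V$ is self-dual, then $Z_V(t) \le e^{\pi^2 \tc(V)/6t}$ for all $t>0$.
In particular, $\dim V_{(n)} \le \exp\big(2\pi\sqrt{\tc(V) n/6}\big)$ for all $n$.
\item If $V$ is self-dual and $M$ is an irreducible ordinary module, then
\begin{equation*}
Z_V(t) \le Z_M(t) \le C \dim M(0)\, t^{-\kappa} Z_V(t).
\end{equation*}
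\end{enumerate}
Thus \eqref{eq:KW} holds up to a polynomial factor, with one and the same $\tc$
for all irreducible modules. The exponent in (1) is attained by freely
generated algebras, and the bound in (2) is asymptotically attained by
$C_2$-cofinite holomorphic ones. Assertion (2) does not require finite
generation.

We then relate $\tc(V)$ to the geometry of $R_V$ and study how it varies with
$V$ (Theorems \ref{thm:local} and \ref{thm:well-ordered}). For a closed point
$\chi$ of $\Spec R_V$, let $\rho(\chi)$ be the rank of the Poisson structure
and $e(\chi)$ the dimension of the Zariski tangent space at $\chi$.
\begin{enumerate}
\item[(4)] If $V$ is self-dual, then $\rho(\chi) \le \tc(V) \le e(\chi)$ at
every point $\chi$.
\item[(5)] For each $d$, the effective central charges of the self-dual vertex
operator algebras strongly generated in weights at most $d$ form a closed
well-ordered subset of $\R$.
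\end{enumerate}
For rational $C_2$-cofinite algebras, the closest earlier bounds are
$\tc \le (\dim R_V - 1)/2$ of Gaberdiel and Neitzke \cite{GN} and the lower
bound by the rank of $V_{(1)}$ of Dong and Mason \cite{DM}. The first
inequality in (3) extends the bound on quantum dimensions of Dong, Jiao and Xu
\cite{DJX}. Assertion (5) is an analogue of the theorem of J{\o}rgensen and
Thurston on hyperbolic volumes \cite{Thurston}.

We do not prove \eqref{eq:KW} in full, for the existence of $A$ and $B$ is not
established here. Also, we derive from (4) the equidimensionality conjecture
of Arakawa and Moreau \cite{AM} only under additional hypotheses
(Corollary \ref{cor:equidim}).

\medskip

The proofs replace modular invariance by two inequalities which compare $t$
with $t/m$ for a positive integer $m$. If $F(t)$ denotes the character of a
freely generated algebra of the same type as $V$, they read
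\begin{equation}\label{eq:two-inequalities}
1 \le \frac{Z_V(t/m)}{Z_V(t)^m} \le \frac{F(t/m)}{F(t)^m}.
\end{equation}
Both come from inserting vectors at $m$ distinct points and expanding the
result at the origin. The right inequality uses only finite generation and
follows from Hermite interpolation. The left one uses only self-duality.
We form a determinant of correlation functions, which is a rational function of
one variable. Self-duality shows that it is nonzero, and the inequality
expresses the fact that it has as many zeros as poles.

Several ideas are borrowed. Our configuration of points is the one underlying
the permutation twisted modules of \cite{BDM}. Counting the zeros of a
determinant is the principle behind the classical Pl\"ucker formulas and the
interpolation determinants of transcendence theory. Expanding $V$ at a point of
$\Spec R_V$ is suggested by the physics of Higgs branches \cite{BMR, BR}, where
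anomaly matching predicts Corollary \ref{cor:symplectic}.

Section \ref{sec:preliminaries} recalls the facts on vertex operator algebras
that we need, and Section \ref{sec:basic} contains four elementary lemmas.
The two halves of \eqref{eq:two-inequalities} are proved in Sections
\ref{sec:lower} and \ref{sec:upper}. Modules are treated in Section
\ref{sec:modules} and the expansion at a point in Section \ref{sec:local}.
Assertion (5) is proved in Section \ref{sec:well-ordered}.

\section{Preliminaries}\label{sec:preliminaries}

All vertex operator algebras in this paper are of CFT type, that is,
$V = \bigoplus_{n \ge 0} V_{(n)}$ with $\dim V_{(n)} < \infty$ and
$V_{(0)} = \C\1$. We write $Y(a,z) = \sum_n a_n z^{-n-1}$, $L(n) = \omega_{n+1}$
and $V_{\le n} = \bigoplus_{i \le n} V_{(i)}$. An admissible module is a weak
module $M = \bigoplus_{n \ge 0} M(n)$ with
$a_i M(n) \subset M(n + \wt a - i - 1)$. We normalize the grading of a nonzero
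module by $M(0) \ne 0$. On any such module we have \cite{LL}
\begin{align}
[a_m, b_n] &= \sum_{i \ge 0} \binom{m}{i} (a_i b)_{m+n-i},
\label{eq:commutator}\\
(a_m b)_n &= \sum_{i \ge 0} (-1)^i \binom{m}{i}
\big( a_{m-i} b_{n+i} - (-1)^m b_{m+n-i} a_i \big).\label{eq:associator}
\end{align}

We need the standard properties of correlation functions \cite{FHL, LL}.
Let $u \in M$, let $u'$ be in the graded dual of $M$, and let
$a^1,\ldots,a^s \in V$ be homogeneous. Then
\begin{equation*}
\la u', Y(a^1,z_1) \cdots Y(a^s,z_s) u \ra
\end{equation*}
is the expansion in $|z_1| > \cdots > |z_s| > 0$ of a rational function, which
does not depend on the order of the factors. This function is a Laurent
polynomial divided by $\prod_{i<j} (z_i - z_j)^{\wt a^i + \wt a^j}$.
Define a bilinear form $\beta$ on $V$ by
\begin{equation*}
a_{\wt a + \wt b - 1}\, b = \beta(a,b) \1
\end{equation*}
for homogeneous $a, b$. It gives the most singular term of the operator product:
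\begin{equation}\label{eq:leading-pole}
\big[ (x-y)^{\wt a + \wt b}\, Y(a,x) Y(b,y) \big]_{x=y} = \beta(a,b)\,\mathrm{id}.
\end{equation}

If $L(1)V_{(1)} = 0$, then $V$ has a symmetric invariant bilinear form
$(\,\cdot\,,\,\cdot\,)$ with $(\1,\1) = 1$ \cite{Li1}. Distinct weight spaces
are orthogonal, and the radical is the maximal ideal of $V$.

\begin{lem}\label{lem:beta}
Let $V$ be self-dual and let $v^1, v^2, \ldots$ be a homogeneous orthonormal
basis with nondecreasing weights. Then
$\det\big(\beta(v^i,v^j)\big)_{1 \le i,j \le D} \ne 0$ for every positive
integer $D \le \dim V$.
\end{lem}

\begin{proof}
The invariance of the form gives
\begin{align*}
\beta(a,b) = (Y(a,1)b, \1)
&= \big(b, Y(e^{L(1)} (-1)^{L(0)} a, 1)\1\big)\\
&= \big(e^{L(1)} b,\, e^{L(1)} (-1)^{L(0)} a\big).
\end{align*}
The span of $v^1,\ldots,v^D$ contains all vectors of weight less than
$\wt v^D$. Hence $e^{L(1)}$ and $(-1)^{L(0)}$ act invertibly on it.
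The form $(\,\cdot\,,\,\cdot\,)$ is nondegenerate on this span, and therefore
so is $\beta$.
\end{proof}

Next we recall Li's filtration \cite{Li2} (see also \cite{Arakawa}). For an
admissible module $M$, let $E^p M$ be the span of the vectors
$a^1_{-1-j_1} \cdots a^s_{-1-j_s} u$ with $a^i \in V$, $u \in M$, $j_i \ge 0$
and $\sum_i j_i \ge p$. Then $E^0 M = M$ and $E^1 M = C_2(M)$, the span of the
vectors $a_{-2}u$. Put $\gr M = \bigoplus_p E^p M/E^{p+1} M$.
The product $a_{-1}b$ makes $\gr V$ a commutative associative algebra, and
$L(-1)$ induces a derivation $\partial$ of it. As a differential algebra,
$\gr V$ is generated by $R_V = E^0V/E^1V$. The operation $a_{-1}u$ makes
$\gr M$ a $\gr V$-module generated by $M/C_2(M)$. Since $E^p M$ is graded and
meets $M(n)$ trivially for $p > n$, the spaces $M$ and $\gr M$ have the same
graded dimension.

For a type $(d_1,\ldots,d_r)$, set
\begin{equation*}
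F(t) = \prod_{i=1}^r \prod_{j \ge 0} \frac{1}{1 - e^{-t(d_i+j)}}, \qquad
H(t) = \prod_{j \ge 0} \frac{1}{1 - e^{-t(j + 1/2)}}.
\end{equation*}
The transformation law of Dedekind's $\eta$-function shows that, as $t \to 0$,
\begin{equation}\label{eq:F-asymptotics}
F(t) \sim (2\pi)^{-r/2} \prod_{i=1}^r (d_i-1)! \cdot t^{\kappa} e^{\pi^2 r/6t},
\qquad H(t) \sim 2^{-1/2} e^{\pi^2/6t}.
\end{equation}
The integer part of a real number $\xi$ is written $[\xi]$.

\section{Basic properties of graded dimensions}\label{sec:basic}

In this section a graded space means a space
$W = \bigoplus_{s \in \frac12\N} W_s$ with $\dim W_s < \infty$. We put
$Z_W(t) = \sum_s \dim W_s\, e^{-ts} \in [0,\infty]$. Let $\sigma_D(W)$ be the
sum of the $D$ smallest degrees in a homogeneous basis of $W$, with
$\sigma_D(W) = \infty$ if $\dim W < D$.

\begin{lem}\label{lem:majorization}
Let $m$ be a positive integer. If $\sigma_D(W') \le m\,\sigma_D(W)$ for every
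positive integer $D \le \dim W$, then $Z_W(t) \le Z_{W'}(t/m)$ for all $t > 0$.
\end{lem}

\begin{proof}
Let $y_1 \le y_2 \le \cdots$ and $mx_1 \le mx_2 \le \cdots$ be the degrees in
homogeneous bases of $W$ and $W'$. By convexity,
\begin{equation*}
\sum_{i \le D} (e^{-tx_i} - e^{-ty_i}) \ge t \sum_{i \le D} e^{-ty_i}(y_i - x_i).
\end{equation*}
The partial sums of $y_i - x_i$ are nonnegative and $e^{-ty_i}$ is
nonincreasing. Summation by parts shows that the right hand side is nonnegative.
\end{proof}

\begin{lem}\label{lem:Cauchy-Binet}
Let $W$ be $\N$-graded and let $n_1, n_2, \ldots$ be the degrees in a
homogeneous basis. For any complex numbers $f_{il}$ and $g_{lj}$, the power
series $\det\big( \sum_l f_{il}\, z^{n_l} g_{lj} \big)_{1 \le i,j \le D}$
has order at least $\sigma_D(W)$ in $z$.
\end{lem}

\begin{proof}
By the Cauchy--Binet formula, the determinant is a sum of constant multiples of
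$z^{n_{l_1} + \cdots + n_{l_D}}$ with $l_1 < \cdots < l_D$.
\end{proof}

If $W$ is $\N$-graded, then
$Z_W(t) = (1 - e^{-t}) \sum_n \dim W_{\le n}\, e^{-tn}$. Consequently, for
linearly independent vectors $w_\mu \in W_{\le n_\mu}$, not necessarily
homogeneous, we have
\begin{equation}\label{eq:independent}
Z_W(t) \ge \sum_\mu e^{-t n_\mu}.
\end{equation}

\begin{lem}\label{lem:monomials}
Let $B \ne 0$ be a graded quotient of a polynomial algebra in countably many
variables $x_\alpha$ of degrees $\delta_\alpha > 0$, where
$\sum_\alpha e^{-t\delta_\alpha} < \infty$ for all $t > 0$. There is a set
$\CS$ of monomials, whose images form a basis of $B$, such that
\begin{equation*}
\prod_\alpha (1 - \xi_\alpha) \sum_{\mu \in \CS} \mu(\xi)
\ \ge\ \prod_\alpha (1 - e^{-t\delta_\alpha}) \cdot Z_B(t)
\end{equation*}
whenever $t > 0$ and $0 < \xi_\alpha \le e^{-t\delta_\alpha}$ for all $\alpha$.
\end{lem}

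\begin{proof}
Order the finitely many monomials of each degree lexicographically. Let $\CS$
consist of those which are not, in $B$, linear combinations of smaller ones.
Then $\CS$ gives a basis of $B$, and every divisor of a member of $\CS$ belongs
to $\CS$.

Take independent random variables $U_\alpha$ uniformly distributed in $(0,1]$,
and let $N_\alpha$ be the largest $n \ge 0$ with $U_\alpha \le \xi_\alpha^n$.
Since $\sum_\alpha \xi_\alpha < \infty$, the product
$\prod_\alpha x_\alpha^{N_\alpha}$ is almost surely a monomial. It equals $\mu$
with probability $\mu(\xi) \prod_\alpha (1 - \xi_\alpha)$. Thus the left hand
side is the probability that it lies in $\CS$. If every $\xi_\alpha$ is
increased to $e^{-t\delta_\alpha}$, the random monomial is replaced by a
multiple of itself, so this probability cannot increase.
\end{proof}

\begin{lem}\label{lem:limit}
Let $f : (0,\infty) \to [0,\infty]$ be nonincreasing, and suppose that
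$f(t/m) \ge m f(t)$ for all $t > 0$ and all positive integers $m$. Then
$\lim_{t \to 0} t f(t) = \sup_{t > 0} t f(t)$.
\end{lem}

\begin{proof}
For $0 < s < t$ and $m = [t/s]$, we have
$s f(s) \ge s f(t/m) \ge sm f(t) \ge (t-s) f(t)$. Hence
$\liminf_{s \to 0} s f(s) \ge t f(t)$ for every $t$.
\end{proof}

\section{Lower bound for $Z_V$}\label{sec:lower}

In this section $V$ is of type $(d_1,\ldots,d_r)$ but need not be simple.
Put $B = \gr V$. It is generated as a differential algebra by elements
$x^1,\ldots,x^r$ of weights $d_1,\ldots,d_r$. As an algebra, it is therefore
generated by the elements $x^i_j = \partial^j x^i/j!$ of weight $d_i + j$,
$j \ge 0$. In particular, $Z_V(t) = Z_B(t) \le F(t)$.

Fix a positive integer $m$ and distinct complex numbers $z_1,\ldots,z_m$.
Since $\partial$ is a derivation of weight one, there is an algebra homomorphism
\begin{equation*}
\Phi : B^{\otimes m} \rightarrow \prod_{n \ge 0} B_{(n)}; \quad
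b^1 \otimes \cdots \otimes b^m \mapsto
(e^{z_1\partial} b^1) \cdots (e^{z_m\partial} b^m).
\end{equation*}

\begin{lem}\label{lem:Hermite}
For all $i$ and $j$, there is an element $y^i_j \in B^{\otimes m}$ with
components of weight at most $d_i + [j/m]$ such that $\Phi(y^i_j) - x^i_j$ has
only components of weight greater than $d_i + j$.
\end{lem}

\begin{proof}
Let $x^i(z) = e^{z\partial}x^i = \sum_n x^i_n z^n$ and $p = [j/m]$.
The map $\Phi$ sends the copy of $\partial^q x^i$ in the $l$-th tensor factor
to the $q$-th derivative of $x^i(z)$ at $z_l$. A polynomial $f$ of degree less
than $m(p+1)$ is determined by the values $f^{(q)}(z_l)$, $0 \le q \le p$,
$1 \le l \le m$. Hence its coefficient of $z^j$ equals
$\sum_{q,l} \lambda_{ql} f^{(q)}(z_l)$ for suitable constants $\lambda_{ql}$.
Let $y^i_j$ be the combination of the above copies of $\partial^q x^i$ with
coefficients $\lambda_{ql}$. Then $\Phi(y^i_j) - x^i_j$ involves only the
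$x^i_n$ with $n \ge m(p+1) > j$.
\end{proof}

\begin{prop}\label{prop:submultiplicative}
The function $P(t) = Z_V(t)/F(t)$ is nondecreasing, and $P(t/m) \le P(t)^m$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:monomials} to $B$ and the generators $x^i_j$.
The choice $\xi_{ij} = e^{-t'(d_i+j)}$ with $t' \ge t$ gives $P(t') \ge P(t)$.

For $\mu \in \CS$, the component of lowest weight of $\Phi(\mu(y))$ is $\mu(x)$
by Lemma \ref{lem:Hermite}. Hence the elements $\mu(y) \in B^{\otimes m}$ are
linearly independent. Put $\xi_{ij} = e^{-t(d_i + [j/m])}$. Then
\eqref{eq:independent} gives
\begin{equation*}
Z_V(t)^m \ge \sum_{\mu \in \CS} \mu(\xi).
\end{equation*}
Each value of $[j/m]$ is taken $m$ times, so
$\prod_{i,j} (1 - \xi_{ij}) = F(t)^{-m}$. Moreover, since $d_i \ge 1$,
\begin{equation*}
m(d_i + [j/m]) \ge m d_i + j - (m-1) \ge d_i + j.
\end{equation*}
Thus $\xi_{ij} \le e^{-(t/m)(d_i+j)}$, and Lemma \ref{lem:monomials} with $t/m$
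in place of $t$ yields $P(t)^m \ge P(t/m)$.
\end{proof}

The function $-\log P(t)$ now satisfies the hypotheses of Lemma
\ref{lem:limit}. Hence $t \log P(t)$ tends to its infimum as $t \to 0$.
Together with \eqref{eq:F-asymptotics} and $1 \le Z_V \le F$, this proves the
following theorem.

\begin{thm}\label{thm:lower}
Let $V$ be of type $(d_1,\ldots,d_r)$. Then the limit
\begin{equation}\label{eq:def-tc}
\tc(V) = \lim_{t \to 0} \frac{6t}{\pi^2} \log Z_V(t)
\end{equation}
exists, $0 \le \tc(V) \le r$, and for all $t > 0$,
\begin{equation*}
Z_V(t)\, e^{-\pi^2 \tc(V)/6t} \ge F(t)\, e^{-\pi^2 r/6t}.
\end{equation*}
For $0 < t \le 1$, the right hand side is at least $C^{-1} t^{\kappa}$, where
$C$ depends only on the type.
\end{thm}

Only the differential algebra $B$ was used in the proof. So the theorem also
applies to the Hilbert series of the arc space of any affine cone, such as
those considered in \cite{BMS}.

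\section{Upper bound for $Z_V$}\label{sec:upper}

In this section $V$ is self-dual but need not be finitely generated.
Fix a positive integer $m$ and let $\zeta = e^{2\pi\sqrt{-1}/m}$.
For tensors $a = a^1 \otimes \cdots \otimes a^m$ and
$b = b^1 \otimes \cdots \otimes b^m$ of homogeneous vectors, consider the
rational function
\begin{equation*}
R_{a,b}(x;y) = \big(\1,\, Y(a^1,x_1) \cdots Y(a^m,x_m)
Y(b^1,y_1) \cdots Y(b^m,y_m) \1\big).
\end{equation*}
It is homogeneous of degree $-\wt a - \wt b$. Set
\begin{equation*}
G_{a,b}(z) = z^{\wt b}\,
R_{a,b}(\zeta, \zeta^2, \ldots, \zeta^m;\, \zeta z, \zeta^2 z, \ldots, \zeta^m z).
\end{equation*}
Let $v^1, v^2, \ldots$ be a homogeneous orthonormal basis of $V$.

\begin{lem}\label{lem:G}
$(1)$ The expansion of $G_{a,b}$ at $z = 0$ has the form
$\sum_l f_l(a)\, z^{\wt v^l} g_l(b)$, where $f_l(a)$ does not depend on $b$ and
$g_l(b)$ does not depend on $a$.

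$(2)$ $G_{a,b}(z) = G_{b,a}(1/z)$.

$(3)$ The poles of $G_{a,b}$ on the Riemann sphere are $m$-th roots of unity,
and they have order at most $\wt a + \wt b$.

$(4)$ With $\epsilon(a) = \prod_i \zeta^{-i \wt a^i}$, we have
\begin{equation*}
\lim_{z \to 1} (1-z)^{\wt a + \wt b} G_{a,b}(z)
= \epsilon(a) \epsilon(b) \prod_{i=1}^m \beta(a^i,b^i).
\end{equation*}
\end{lem}

\begin{proof}
Inserting the basis between the two groups of vertex operators, we obtain
\begin{align*}
z^{\wt b} R_{a,b}(x; zy) = \sum_l z^{\wt v^l}
&\big(\1, Y(a^1,x_1) \cdots Y(a^m,x_m) v^l\big)\\
&\cdot \big(v^l, Y(b^1,y_1) \cdots Y(b^m,y_m) \1\big).
\end{align*}
For each power of $z$, this is an identity of rational functions of $x$ and
$y$. These functions are regular when the $x_i$ are distinct and nonzero and
the $y_i$ are distinct and nonzero. We may therefore put $x_i = y_i = \zeta^i$,
which gives (1). Assertion (2) follows from the homogeneity of $R_{a,b}$ and
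the symmetry $R_{a,b}(x;y) = R_{b,a}(y;x)$.

By (1) and (2) there is no pole at $0$ or $\infty$. At any other point, the only
factors of the denominator of $R_{a,b}$ which can vanish are the $x_i - y_{i'}$.
At $z = \zeta^j$ the vanishing ones are $x_{i+j} - y_i$, $1 \le i \le m$, with
indices modulo $m$. Their exponents add up to $\wt a + \wt b$. This proves (3).

Finally, $R_{a,b} \prod_i (x_i - y_i)^{\wt a^i + \wt b^i}$ is regular at
$x_i = y_i = \zeta^i$. Its value there is $\prod_i \beta(a^i,b^i)$, by $m$
applications of \eqref{eq:leading-pole}. Our substitution gives
$x_i - y_i = \zeta^i(1-z)$, and (4) follows.
\end{proof}

\begin{prop}\label{prop:supermultiplicative}
$Z_V(t)^m \le Z_V(t/m)$ for all $t > 0$.
\end{prop}

\begin{proof}
The tensor products of the $v^l$ form an orthonormal basis of the self-dual
vertex operator algebra $V^{\otimes m}$. List them as $u^1, u^2, \ldots$ in
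order of nondecreasing weight. For $D \le \dim V^{\otimes m}$, set
\begin{equation*}
\Delta(z) = \det\big( G_{u^i,u^j}(z) \big)_{1 \le i,j \le D}, \qquad
\sigma = \sum_{i \le D} \wt u^i = \sigma_D(V^{\otimes m}).
\end{equation*}
By Lemma \ref{lem:G} (4) and Lemma \ref{lem:beta} for $V^{\otimes m}$, the
function $(1-z)^{2\sigma} \Delta(z)$ has a nonzero limit at $z = 1$. Hence
$\Delta \ne 0$. By Lemma \ref{lem:G} (3), it has at most $2m\sigma$ poles,
counted with multiplicity. By Lemma \ref{lem:G} (1), (2) and Lemma
\ref{lem:Cauchy-Binet}, it vanishes to order at least $\sigma_D(V)$ at both $0$
and $\infty$. A nonzero rational function has as many zeros as poles, so
\begin{equation*}
\sigma_D(V) \le m\, \sigma_D(V^{\otimes m}).
\end{equation*}
The assertion now follows from Lemma \ref{lem:majorization}.
\end{proof}

\begin{thm}\label{thm:upper}
Let $V$ be self-dual. Then the limit \eqref{eq:def-tc} exists in $[0,\infty]$
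and equals $\sup_{t>0} (6t/\pi^2) \log Z_V(t)$. If it is finite, then
\begin{equation*}
Z_V(t) \le e^{\pi^2 \tc(V)/6t}, \qquad
\dim V_{\le n} \le \exp\big( 2\pi \sqrt{\tc(V)\, n/6} \big)
\end{equation*}
for all $t > 0$ and $n \ge 0$.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:limit} to $\log Z_V(t)$. For the last inequality, take the
infimum over $t$ in $\dim V_{\le n} \le e^{tn} Z_V(t)$.
\end{proof}

In particular, $\tc(V) > 0$ unless $V = \C\1$. Theorems \ref{thm:lower} and
\ref{thm:upper} also restrict the constants in \eqref{eq:KW}. If that formula
holds for a self-dual $V$ of type $(d_1,\ldots,d_r)$ and $M = V$, then
$0 \le B \le \kappa$, and $A \le 1$ in the case $B = 0$.

\section{Cardy's formula for modules}\label{sec:modules}

We first show that no module is smaller than the simple vacuum module.

\begin{prop}\label{prop:smallest}
Suppose $L(1)V_{(1)} = 0$ and let $\overline{V}$ be the simple quotient of $V$.
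Then $Z_{\overline{V}}(t) \le Z_M(t)$ for every nonzero admissible $V$-module
$M$ and all $t > 0$.
\end{prop}

\begin{proof}
We may assume that every $M(n)$ is finite dimensional. Choose $u \in M(0)$ and
$u' \in M(0)^*$ with $\la u',u \ra = 1$. For homogeneous $a$, write
$a[n] = a_{\wt a - 1 + n}$. This operator lowers the degree by $n$.
The rational function
\begin{equation*}
G_{a,b}(z) = z^{\wt b} \la u', Y(a,1) Y(b,z) u \ra
\end{equation*}
has the expansions
\begin{equation*}
\sum_{n \ge 0} z^n \la u', a[n]\, b[-n] u \ra, \qquad
\sum_{n \ge 0} z^{-n} \la u', b[n]\, a[-n] u \ra
\end{equation*}
at $0$ and $\infty$, respectively. Its only possible pole is $z = 1$, where
$(1-z)^{\wt a + \wt b} G_{a,b}(z)$ tends to $\beta(a,b)$ by
\eqref{eq:leading-pole}.

The form $\beta$ factors through $\overline{V}$, which is self-dual. Let
$v^1, v^2, \ldots \in V$ be homogeneous lifts of a basis of $\overline{V}$ as
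in Lemma \ref{lem:beta}. Then $\det( G_{v^i,v^j} )_{1 \le i,j \le D}$ is
nonzero, and its only possible pole is $z = 1$, of order
$2\sigma_D(\overline{V})$. Inserting a homogeneous basis of $M$ in the two
expansions and using Lemma \ref{lem:Cauchy-Binet}, we see that it vanishes to
order at least $\sigma_D(M)$ at both $0$ and $\infty$. Hence
$\sigma_D(M) \le \sigma_D(\overline{V})$, and Lemma \ref{lem:majorization}
applies.
\end{proof}

For example, let $\g$ be a simple Lie algebra and $k$ any noncritical complex
level. Then the simple vacuum module $L_{\widehat{\g}}(k,0)$ has the smallest
$Z_M(t)$ among all nonzero $\N$-graded $\widehat{\g}$-modules of level $k$.

The opposite estimate comes from the usual spanning set argument
(cf.\ \cite{KL, Li2}).

\begin{lem}\label{lem:module-upper}
Let $V$ be of type $(d_1,\ldots,d_r)$ and let $M$ be an admissible module
generated by $M(0)$, with $\dim M(0) < \infty$. Then
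\begin{equation*}
Z_M(t) \le \dim M(0)\, Z_V(t) \prod_{i=1}^r \prod_{n=1}^{d_i-1} \frac{1}{1-e^{-tn}}.
\end{equation*}
\end{lem}

\begin{proof}
Let $C_1(M)$ be the span of the vectors $a_{-1}u$ with $\wt a > 0$. It contains
$a_n u$ for all $n < 0$ and $\wt a > 0$. The quotient of $\gr M$ by the action
of the positive weight part of $\gr V$ is a quotient of $M/C_1(M)$. By the
graded Nakayama lemma, $Z_M \le Z_{M/C_1(M)} Z_V$.

Let $a^1,\ldots,a^r$ be the strong generators. Call $d_{i_1} + \cdots + d_{i_s}$
the height of a monomial $a^{i_1}_{n_1} \cdots a^{i_s}_{n_s}$. By
\eqref{eq:associator}, a mode of a vector of weight $h$ acts on any given vector
as a combination of monomials of height at most $h$. Since
$\wt (a^i_l a^j) < d_i + d_j$ for $l \ge 0$, it follows from
\eqref{eq:commutator} that the factors of a monomial can be permuted modulo
monomials of smaller height.

Place the factors $a^i_n$ with $n < 0$ on the left and those with
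$n \ge d_i - 1$ on the right. The latter map $M(0)$ into itself. By induction
on the height, $M/C_1(M)$ is spanned by ordered monomials in the $a^i_n$,
$0 \le n \le d_i - 2$, applied to $M(0)$. These operators raise the degree by
$1, \ldots, d_i - 1$, which gives the assertion.
\end{proof}

\begin{thm}\label{thm:modules}
Let $V$ be self-dual of type $(d_1,\ldots,d_r)$ and let $M$ be an irreducible
ordinary $V$-module. Then for $0 < t \le 1$,
\begin{equation*}
Z_V(t) \le Z_M(t) \le C \dim M(0)\, t^{-\kappa} Z_V(t)
\end{equation*}
and
\begin{equation*}
C^{-1} t^{\kappa} \le Z_M(t)\, e^{-\pi^2 \tc(V)/6t} \le C \dim M(0)\, t^{-\kappa},
\end{equation*}
where $C$ depends only on the type. If $V \ne \C\1$, then
\begin{equation*}
\log \sum_{i \le n} \dim M(i) \sim 2\pi \sqrt{\tc(V)\, n/6} \qquad (n \to \infty).
\end{equation*}
\end{thm}

\begin{proof}
The first line follows from Proposition \ref{prop:smallest} and Lemma
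\ref{lem:module-upper}, as $\sum_i (d_i - 1) \le \kappa$. The second then
follows from Theorems \ref{thm:lower} and \ref{thm:upper}. For the last
assertion we use the Tauberian theorem of Hardy and Ramanujan \cite{HR}:
if $a_n \ge 0$ and $\log \sum_n a_n e^{-tn} \sim \lambda/t$ with $\lambda > 0$,
then $\log \sum_{i \le n} a_i \sim 2\sqrt{\lambda n}$.
\end{proof}

Let us check that $\tc(V)$ is the usual effective central charge when $V$ is
self-dual, rational and $C_2$-cofinite. Let $c$ be the central charge,
$M^0, \ldots, M^p$ the irreducible modules, $h_j$ their lowest weights and
$h = \min_j h_j$. The $h_j$ are rational, and the characters transform under
$\tau \mapsto -1/\tau$ by an invertible matrix $(S_{ij})$ \cite{DLM, Zhu}. Hence
\begin{equation*}
\lim_{t \to 0} Z_{M^i}(t)\, e^{-\pi^2 (c - 24h)/6t}
= \sum_{h_j = h} S_{ij} \dim M^j(0),
\end{equation*}
and the right hand side is nonzero for some $i$. Theorem \ref{thm:modules} now
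gives $\tc(V) = c - 24h$.

\section{Expansion at a point of $\Spec R_V$}\label{sec:local}

Let $V$ be of type $(d_1,\ldots,d_r)$ with strong generators $a^1,\ldots,a^r$.
Let $X_V$ be the associated variety of $V$, that is, the variety of algebra
homomorphisms $R_V \rightarrow \C$. Fix $\chi \in X_V$ and regard it as a
linear form on $V$. Thus
\begin{equation}\label{eq:chi}
\chi(\1) = 1, \qquad \chi(a_{-1}b) = \chi(a)\chi(b), \qquad
\chi(a_n b) = 0 \quad (n \le -2).
\end{equation}

Put $\fm = \Ker \chi$. For $s \in \frac12\Z$, let $\CG^s$ be the span of the
vectors
\begin{equation}\label{eq:local-monomial}
b^1_{-1-j_1} \cdots b^p_{-1-j_p} \1, \qquad
p \ge 0, \quad b^i \in \fm, \quad j_i \ge 0, \quad
\sum_i (j_i + \tfrac12) \ge s.
\end{equation}
Then $\CG^s = V$ for $s \le 0$, $\CG^{1/2} = \fm$ and
$\CG^1 = C_2(V) + \fm_{-1}\fm$. Hence $\CG^{1/2}/\CG^1$ is the cotangent space
of $\Spec R_V$ at $\chi$. Its dimension is $e(\chi)$, and $\rho(\chi)$ is the
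rank of the skew form $\chi(a_0 b)$ on it.

\begin{lem}\label{lem:filtration}
If $u \in \CG^s$, $v \in \CG^{s'}$ and $n \in \Z$, then
$u_n v \in \CG^{s+s'-n-1}$.
\end{lem}

\begin{proof}
We first show that $a_n \CG^{s'} \subset \CG^{s'-n-1/2}$ for $a \in \fm$.
This is the definition if $n < 0$. For $n \ge 0$, we use induction on the
length of a vector \eqref{eq:local-monomial}, starting from $a_n\1 = 0$. Write
the vector as $b_{-1-j} v'$, where $v' \in \CG^{s'-j-1/2}$ is shorter. Then
\begin{equation*}
a_n b_{-1-j} v' = b_{-1-j} a_n v'
+ \sum_{i \ge 0} \binom{n}{i} (a_i b)_{n-1-j-i} v'.
\end{equation*}
The first term lies in $\CG^{s'-n-1/2}$ by induction. Write
$a_i b = \chi(a_i b)\1 + b'$ with $b' \in \fm$. The contribution of $b'$ lies in
$\CG^{s'-n+i}$. The contribution of $\1$ vanishes unless $j = n-i$, and then it
lies in $\CG^{s'-n+i-1/2}$. This proves the claim.

The general case follows by induction on the length of $u$, the case $u = \1$
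being clear. Indeed, let $u = a_{-1-j}u'$ with $u' \in \CG^{s-j-1/2}$. By
\eqref{eq:associator}, $u_n$ is a sum of multiples of $a_{-1-j-i} u'_{n+i}$ and
$u'_{n-1-j-i} a_i$. Each of these shifts the filtration by at least $s-n-1$.
\end{proof}

We call
\begin{equation*}
V^\chi = \bigoplus_{s \in \frac12\N} \CG^s/\CG^{s+1/2}
\end{equation*}
the tangent cone of $V$ at $\chi$. By Lemma \ref{lem:filtration}, for
$a \in \fm$ the mode $a_n$ induces an operator of degree $-n-\frac12$ on
$V^\chi$, which depends only on the class of $a$ in $\CG^{1/2}/\CG^1$.
Decomposing $a_i b$ in \eqref{eq:commutator} as in the above proof, we find that
\begin{equation}\label{eq:Weyl}
[a_m, b_n] = \delta_{m+n+1,0}\, \chi(a_0 b) \quad \text{on } V^\chi
\end{equation}
for $a, b \in \fm$. In particular, the operators $a_{-1-j}$, $j \ge 0$,
commute. They generate $V^\chi$ from $\1$.

\begin{lem}\label{lem:cone-bounds}
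$(1)$ $H(t)^{\rho(\chi)} \le Z_{V^\chi}(t) \le H(t)^{e(\chi)}$.

$(2)$ $Z_{V^\chi}(t) \le Z_V(t) H(t)^r/F(t)$.
\end{lem}

\begin{proof}
As a graded space, $V^\chi$ is a quotient of a polynomial algebra with
$e(\chi)$ variables in each degree $j + \frac12$. This gives the upper bound in
(1). Choose $b^i, c^i \in \fm$, $1 \le i \le \rho(\chi)$, with
$\chi(c^i_0 b^l) = \delta_{il}$. By \eqref{eq:Weyl}, the operator $c^i_j$ with
$j \ge 0$ acts as the partial derivative with respect to $b^i_{-1-j}$ on the
polynomials in the negative modes of the $b^l$ applied to $\1$. As
$\1 \ne 0$ in $V^\chi$, no nonzero polynomial of this kind annihilates $\1$.
This gives the lower bound.

The vectors $\bar{a}^i = a^i - \chi(a^i)\1$ span $\CG^{1/2}/\CG^1$. So $V^\chi$
is also a quotient of the polynomial algebra in the $\bar{a}^i_{-1-j}$ by a
homogeneous ideal. Let $\CS$ be as in Lemma \ref{lem:monomials}. Applying the
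monomials of $\CS$, with the factors in any order, to $\1 \in V$, we obtain
linearly independent vectors of $V$. The operator $\bar{a}^i_{-1-j}$ maps
$V_{\le n}$ into $V_{\le n + d_i + j}$. Put $\xi_{ij} = e^{-t(d_i+j)}$, which is
at most $e^{-t(j+1/2)}$. Then \eqref{eq:independent} and Lemma
\ref{lem:monomials} give
\begin{equation*}
\frac{Z_V(t)}{F(t)} \ge \prod_{i,j} (1-\xi_{ij}) \sum_{\mu \in \CS} \mu(\xi)
\ge \frac{Z_{V^\chi}(t)}{H(t)^r}. \qedhere
\end{equation*}
\end{proof}

\begin{prop}\label{prop:cone-lower}
If $V$ is self-dual, then $Z_V(t) \le Z_{V^\chi}(t)$.
\end{prop}

\begin{proof}
Take $v^1,\ldots,v^D$ as in Lemma \ref{lem:beta}, let $W$ be their span, and put
\begin{equation*}
\Delta(z) = \det\big( \chi(Y(v^i,z) v^j) \big)_{1 \le i,j \le D}.
\end{equation*}
By \eqref{eq:chi}, the $(i,j)$ entry is a polynomial in $z^{-1}$ of degree at
most $\wt v^i + \wt v^j$, and its coefficient in that degree is
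$\beta(v^i,v^j)$. Hence $\Delta$ is a nonzero polynomial in $z^{-1}$ of degree
$2\sigma_D(V)$.

Let $s_1 \le s_2 \le \cdots$ be the degrees in a homogeneous basis of $V^\chi$.
Put $s_i = \infty$ for $i > \dim V^\chi$, and $\CG^\infty = \bigcap_s \CG^s$.
Since $\dim V/\CG^{s_i} \le i-1$, the space $W$ has a basis $u^1,\ldots,u^D$
with $u^i \in \CG^{s_i}$. As $\chi$ vanishes on $\CG^{1/2}$, Lemma
\ref{lem:filtration} shows that $\chi(u^i_n u^j) = 0$ for $n + 1 < s_i + s_j$.
Computing $\Delta$ in this basis, we see that it has order at least
$2\sigma_D(V^\chi)$ in $z^{-1}$. Thus $\sigma_D(V^\chi) \le \sigma_D(V)$, and
Lemma \ref{lem:majorization} applies.
\end{proof}

By \eqref{eq:F-asymptotics}, $H(t)^r/F(t) = O(t^{-\kappa})$ as $t \to 0$.
We have therefore proved that the tangent cone at any point has the same growth
as $V$.

\begin{thm}\label{thm:local}
Let $V$ be self-dual and finitely strongly generated, and let $\chi \in X_V$.

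$(1)$ $\lim_{t \to 0} (6t/\pi^2) \log Z_{V^\chi}(t) = \tc(V)$.

$(2)$ $Z_V(t) \le H(t)^{e(\chi)}$ for all $t > 0$.

$(3)$ $\rho(\chi) \le \tc(V) \le e(\chi)$.
\end{thm}

In the next two corollaries $V$ is as in the theorem.

\begin{cor}\label{cor:symplectic}
Let $X$ be an irreducible component of $X_V$ along which $\Spec R_V$ is
generically reduced. Then $\tc(V) \le \dim X$, with equality if $X$ contains an
open symplectic leaf.
\end{cor}

\begin{proof}
At a general point $\chi$ of $X$ we have $e(\chi) = \dim X$. If there is an open
leaf, then $\rho(\chi) = \dim X$ as well.
\end{proof}

Let $J_\infty R_V$ be the differential algebra freely generated by the algebra
$R_V$, that is, the coordinate ring of the arc space of $\Spec R_V$.
It maps onto $\gr V$, and $V$ is called classically free if this map is
bijective.

\begin{cor}\label{cor:equidim}
Suppose that the kernel of $J_\infty R_V \rightarrow \gr V$ consists of
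nilpotent elements, as is the case if $V$ is classically free. Then
$\dim X_V \le \tc(V)$. If moreover $\Spec R_V$ is generically reduced, then
every irreducible component of $X_V$ has dimension $\tc(V)$.
\end{cor}

\begin{proof}
Let $x^1,\ldots,x^n$ be a homogeneous system of parameters of $R_V$, where
$n = \dim X_V$. The corresponding map $X_V \rightarrow \C^n$ is \'etale on a
nonempty open set. Hence every arc in $\C^n$ with general origin lifts to $X_V$,
and the $\partial^j x^i$ are algebraically independent in $J_\infty R_V$ modulo
its nilradical. By the hypothesis they are algebraically independent in $\gr V$,
so $\tc(V) \ge n$ by \eqref{eq:F-asymptotics}. The second assertion follows from
Corollary \ref{cor:symplectic}.
\end{proof}

\section{The set of effective central charges}\label{sec:well-ordered}

Let $\CE_d$ be the set of the numbers $\tc(V)$, where $V$ runs over the
self-dual vertex operator algebras strongly generated by $V_{\le d}$.
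We study it by showing that the condition $\tc(V) \le \gamma$ is Zariski closed
in the structure constants.

Fix a type $(d_1,\ldots,d_r)$. By a word we mean a formal expression
$a^{i_1}_{-n_1} \cdots a^{i_s}_{-n_s}\1$ with $s \ge 0$ and all $n_j \ge 1$.
There are finitely many words of each weight. Given $V$ of this type, choose
strong generators $a^1,\ldots,a^r$ and write each $a^i_l a^j$,
$0 \le l < d_i + d_j$, as a linear combination of the words of its weight.
The coefficients form a point $p(V) \in \C^N$, where $N$ depends only on the type.

\begin{lem}\label{lem:universal}
For any words $\mu$ and $\nu$, there is a polynomial $\beta_{\mu\nu}$ on $\C^N$
such that $\beta(\mu,\nu) = \beta_{\mu\nu}(p(V))$ for all $V$ of the given type.
\end{lem}

\begin{proof}
We claim that a monomial $a^{i_1}_{n_1} \cdots a^{i_s}_{n_s}\1$ with arbitrary
integers $n_j$ is a linear combination of words whose coefficients are
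polynomials in $p(V)$ independent of $V$. We use induction on the height, as in
the proof of Lemma \ref{lem:module-upper}. If some $n_j$ is nonnegative, move
that factor to the right by \eqref{eq:commutator} until it annihilates $\1$.
Each commutator of a mode of $a^i$ with a mode of $a^{i'}$ is a combination of
modes of words of weight less than $d_i + d_{i'}$, with coefficients linear in
$p(V)$. Expand these by \eqref{eq:associator} and discard the terms which pass
through a negative weight. What remains is a finite sum, independent of $V$, of
monomials of smaller height. This proves the claim. Now expand
$\mu_{\wt\mu + \wt\nu - 1}\nu$ by \eqref{eq:associator} and apply the claim.
\end{proof}

\begin{prop}\label{prop:closed}
For $\gamma \ge 0$ there are Zariski closed sets $Q_\gamma \subset \C^N$,
increasing with $\gamma$, such that a self-dual $V$ of the given type satisfies
$\tc(V) \le \gamma$ if and only if $p(V) \in Q_\gamma$.
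\end{prop}

\begin{proof}
Let $r_n(p)$ be the rank of the matrix $(\beta_{\mu\nu}(p))$, where $\mu$ and
$\nu$ run over the words of weight at most $n$. Let $Q_\gamma$ be the set of
$p$ such that
\begin{equation*}
(1 - e^{-t}) \sum_{n \le n_0} r_n(p)\, e^{-tn} \le e^{\pi^2 \gamma/6t}
\end{equation*}
for all $t > 0$ and all $n_0$. It is Zariski closed, because ranks are lower
semicontinuous. If $V$ is self-dual, then $r_n(p(V)) = \dim V_{\le n}$ by Lemmas
\ref{lem:beta} and \ref{lem:universal}. So $p(V) \in Q_\gamma$ means that
$Z_V(t) \le e^{\pi^2\gamma/6t}$ for all $t$. By Theorem \ref{thm:upper}, this is
equivalent to $\tc(V) \le \gamma$.
\end{proof}

For instance, the points $p(L_{\widehat{\g}}(k,0))$ can be chosen to run along a
line as $k$ varies. For generic $k$ the algebra is freely generated, so that
$\tc = \dim \g$. Hence for any $\gamma < \dim \g$, only finitely many complex
levels $k$ satisfy $\tc(L_{\widehat{\g}}(k,0)) \le \gamma$.

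\begin{thm}\label{thm:well-ordered}
For every $d$, the set $\CE_d$ is a closed well-ordered subset of $\R$.
\end{thm}

\begin{proof}
Let $V^1, V^2, \ldots$ be self-dual and strongly generated in weights at most
$d$, and suppose that the sequence $\gamma_j = \tc(V^j)$ is bounded. By Theorem
\ref{thm:upper}, the dimensions of the spaces $V^j_{\le d}$ are bounded. After
passing to a subsequence, we may thus assume that all $V^j$ are of one type
$(d_1,\ldots,d_r)$ with $d_i \le d$.

If the $\gamma_j$ were strictly decreasing, then $p(V^j)$ would lie in
$Q_{\gamma_j}$ but not in $Q_{\gamma_{j+1}}$. The $Q_{\gamma_j}$ would form an
infinite strictly decreasing chain of Zariski closed subsets of $\C^N$, which is
impossible. Hence $\CE_d$ is well-ordered.

Suppose now that $\gamma_j$ converges to $\gamma$. Choose a nonprincipal
ultrafilter $\CU$ on the index set. Let $W_{(n)}$ be the ultraproduct of the
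spaces $V^j_{(n)}$ and put $W = \bigoplus_n W_{(n)}$. The ultrapower of $\C$ is
algebraically closed of characteristic zero and has the cardinality of $\C$, so
we may identify it with $\C$. For vectors of given weights, each coefficient of
the Jacobi identity involves a bounded number of terms. Therefore $W$ is a
vertex operator algebra. It inherits a nondegenerate invariant form, it is of
type $(d_1,\ldots,d_r)$, and $\dim W_{(n)} = \lim_{\CU} \dim V^j_{(n)}$.
All the series $Z_{V^j}$ are dominated termwise by $F$. It follows that
$Z_W(t) = \lim_{\CU} Z_{V^j}(t)$ for every $t > 0$.

By Theorems \ref{thm:lower} and \ref{thm:upper}, every self-dual $V$ of our
type satisfies
\begin{equation*}
0 \le \tc(V) - \frac{6t}{\pi^2} \log Z_V(t) \le r - \frac{6t}{\pi^2} \log F(t).
\end{equation*}
Applying this to $W$ and to the $V^j$, we see that $|\tc(W) - \gamma|$ is at
most the right hand side. The latter tends to $0$ with $t$ by
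\eqref{eq:F-asymptotics}. Thus $\gamma = \tc(W) \in \CE_d$, and $\CE_d$ is closed.
\end{proof}

\end{document}
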